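\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{On local-to-global rigidity of graphs and coherence of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A graph $F$ is local-to-global rigid if, for some $r$, it covers every connected graph whose balls of radius $r$ all occur in $F$. Given a group $\Gamma$, consider the quasi-transitive graphs whose automorphism group maps to $\Gamma$ with compact open kernel. We prove that all these graphs are rigid if and only if $\Gamma$ is coherent in the following strong sense: every finitely generated group which maps to $\Gamma$ with finite kernel is finitely presented, and has a coherent group algebra over each $\F_p$.

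We also construct, for every $n\geq 3$, a Cayley graph of $\PSL(n,\Z)$ which is not rigid. The case $n=3$ answers a question of de la Salle and Tessera.

The proofs combine non-Abelian cocycles, point-line configurations and a `ping-pong' argument.
\end{abstract}

\section{Introduction}
When do the balls of a fixed radius determine a graph, up to coverings? Benjamini and Ellis \cite{BE} proved that a connected graph which looks like the lattice $\Z^d$ up to distance $3$ from each vertex is covered by that lattice. They asked for a description of the graphs which behave in the same way. We relate this problem to a classical finiteness property of groups and rings.

All our graphs are locally finite. A connected graph $F$ is {\em quasi-transitive} if $\Aut(F)$ has finitely many orbits on its vertices.

\begin{definition}
A graph $Y$ is {\em $r$-locally $F$} if each ball of radius $r$ in $Y$ is isomorphic, as a rooted graph, to a ball of radius $r$ in $F$. We call $F$ {\em local-to-global rigid} ({\em LG-rigid}) if, for some $r$, it covers every connected graph which is $r$-locally $F$.
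\end{definition}

Benjamini and Georgakopoulos conjectured that every Cayley graph of a finitely presented group is LG-rigid (see \cite{BE}). De la Salle and Tessera \cite{dST} proved this when $\Aut(F)$ has finite vertex-stabilisers, and for virtually free groups. They deduced it for {\em torsion-free} groups of polynomial growth and {\em torsion-free} irreducible lattices in semisimple Lie groups. They also found counterexamples of two kinds. The first are Cayley graphs of certain groups with a central subgroup of order $2$, such as $\SL(4,\Z)$; these come from finitely generated subgroups with infinite second cohomology \cite{dST}. The second come from buildings in positive characteristic \cite{dST2}. Later, Escalier \cite{Esc} proved rigidity for many torsion-free $p$-adic lattices, and Leemann and de la Salle \cite{LS} showed that every finitely presented group has at least one rigid Cayley graph.

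For many groups, the automorphism group of any Cayley graph is discrete modulo a compact normal subgroup. This holds for groups of polynomial growth \cite{Tro}, for irreducible lattices in centre-free semisimple Lie groups without compact factors (apart from the virtually free ones) \cite{BFS}, and for the other `graphically discrete' groups listed in \cite{MSSW}. Torsion-freeness is used in \cite{dST} to make the compact subgroup trivial. Our aim is to understand what happens when it is not.

\begin{definition}
Let $\Gamma$ be a group. A quasi-transitive graph $F$ is {\em modelled on $\Gamma$} if there is a homomorphism $\Aut(F)\to\Gamma$ whose kernel is compact and open (for the topology of pointwise convergence).
\end{definition}

Recall that a ring is {\em coherent} if every homomorphism between finitely generated free left modules has finitely generated kernel.

\begin{definition}
A group $\Gamma$ is {\em fully coherent} if, whenever $H$ is a finitely generated group admitting a homomorphism to $\Gamma$ with finite kernel, $H$ is finitely presented and $\F_pH$ is coherent for every prime $p$.
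\end{definition}

Our main result is the following `rigidity' theorem.

\begin{theorem}\label{thm:main}
For any group $\Gamma$, the following are equivalent.
\begin{enumerate}
\item[(i)] Every graph modelled on $\Gamma$ is LG-rigid.
\item[(ii)] $\Gamma$ is fully coherent.
\end{enumerate}
\end{theorem}

No assumption is made on the compact kernel, which may be non-Abelian, and the extension need not split. Known coherence results now give rigidity in the presence of torsion.

\begin{corollary}\label{cor:examples}
Let $\Gamma$ be a non-uniform lattice in $\PSL(2,\mathbb{C})$, a uniform lattice in $\PSL(2,\mathbb{R})$, or a finitely generated group of polynomial growth. Then every Cayley graph of $\Gamma$ is LG-rigid.
\end{corollary}

The last case was conjectured in \cite{BE2}. De la Salle and Tessera \cite{dST} asked which lattices in semisimple Lie groups have only rigid Cayley graphs, and in particular whether $\PSL(3,\Z)$ does. This group has no centre, and no finitely generated subgroup of it is known to have infinite second cohomology, so their construction does not apply. Our second result is a `flexibility' theorem which settles this case.

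\begin{theorem}\label{thm:psl}
For every $n\geq3$, the group $\PSL(n,\Z)$ has a Cayley graph which is not LG-rigid. So does each of its finite-index subgroups which contains a Klein four-group.
\end{theorem}

By \cite{dST}, the conclusion fails for $n=2$, and it fails for every torsion-free subgroup of finite index. The algebraic ingredient of Theorem \ref{thm:psl} is the following.

\begin{proposition}\label{prop:ring}
For any field $k$, the group algebra $k[\SL(3,\Z)]$ is not coherent.
\end{proposition}

We remark that several of our tools have precedents. Twisting a graph by a class which is locally but not globally trivial, and marking pairs of vertices by their numbers of common neighbours, are ideas from \cite{dST}. We encode linear equations in graphs in the manner of Cai, F\"urer and Immerman \cite{CFI}. The dictionary between group shifts and modules goes back to Kitchens and Schmidt \cite{KS}; see also \cite{CCP}. The proof of Proposition \ref{prop:ring} is inspired by Bestvina--Brady Morse theory \cite{BB}, the `states' of Jankiewicz, Norin and Wise \cite{JNW}, and the `sizeable' graphs of Lodha \cite{Lod}. Its last step, which passes from a power series solution to incoherence, is in the spirit of Fisher, Linton and S\'anchez-Peralta \cite{FLS}.

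The paper is organised as follows. Section 2 collects standard tools. In section 3 we prove Theorem \ref{thm:main} and Corollary \ref{cor:examples}. Section 4 contains the proof of Proposition \ref{prop:ring}, and in section 5 we deduce Theorem \ref{thm:psl}. Each of these three sections has its own notation. We end with some open problems in section 6.

\section{Definitions, background and tools}

\subsubsection*{Graphs and coverings}
A {\em covering map} is a graph homomorphism which is bijective on the set of neighbours of each vertex. It maps each ball onto the ball of the same radius about the image of its centre. Counting vertices gives the following.

\begin{fact}\label{fact:self}
If $F$ is vertex-transitive and $Y$ is $r$-locally $F$, then any covering map $F\to Y$ is injective on balls of radius $r$. In particular, a covering map from a connected vertex-transitive graph to itself is an automorphism.
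\end{fact}

\begin{fact}\label{fact:extend}
(\cite[Lemma 4.1]{dST}; it follows from compactness.) Let $F$ be quasi-transitive. For each $\rho$ there exists $\rho'$ such that any isomorphism between two rooted balls of radius $\rho'$ in $F$ agrees, on the ball of radius $\rho$, with an automorphism of $F$.
\end{fact}

\begin{fact}\label{fact:colour}
A directed graph with arcs coloured $1,\ldots,m$, in which each vertex meets at least two arcs, can be encoded as a simple graph. Attach a pendant edge to each vertex, and replace each arc $xy$ of colour $i$ by a path $xuu'y$, with pendant paths of lengths $2i$ and $2i+1$ at $u$ and $u'$. Covering maps preserve degrees, so the automorphisms and covering maps of the encoded graphs correspond to those of the coloured ones.
\end{fact}

\subsubsection*{Group algebras and duality}

\begin{fact}\label{fact:coherent}
Let $k$ be a field. Since $kH$ is free over the group algebra of any subgroup, coherence of $kH$ passes to subgroups of $H$ and to overgroups of finite index. For the same reason, $kH$ is coherent if $kH'$ is coherent for all finitely generated $H'\leq H$.
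\end{fact}

A {\em local map} is an $H$-equivariant linear map $\alpha:(k^a)^H\to(k^b)^H$ such that $\alpha(x)(1)$ depends on only finitely many coordinates of $x$. Local maps are exactly the transposes of $kH$-homomorphisms $(kH)^b\to(kH)^a$.

\begin{lemma}\label{lem:dual}
Let $(kH)^b\to M$ be a homomorphism of $kH$-modules with kernel $Z$, and let $\partial:\Hom_k(M,k)\to(k^b)^H$ be its transpose.
\begin{enumerate}
\item[(i)] If $Z$ is finitely generated, then $\im\partial$ is the kernel of a local map.
\item[(ii)] Suppose that $H$ is finitely generated and $Z$ is not. Then for every $\rho$ there are uncountably many $\varepsilon\in(k^b)^H$, distinct modulo $\im\partial$, each of which agrees on every ball of radius $\rho$ with some element of $\im\partial$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\im\partial=Z^\perp$, which gives (i). Let $Z_\rho$ be the submodule generated by the elements of $Z$ supported in a ball of radius $\rho$; it is finitely generated. The elements $\varepsilon$ with the property in (ii) form $Z_\rho^\perp$. Now $Z_\rho^\perp/Z^\perp$ is the dual of the infinite-dimensional space $Z/Z_\rho$, so it is uncountable.
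\end{proof}

\section{Proof of the `rigidity' theorem}

We begin with (ii)$\Rightarrow$(i). Let $G=\Aut(F)$, and let $\pi:G\to\Gamma$ have compact open kernel $N$, where $\Gamma$ is fully coherent. We may assume that $\pi$ is onto. Since $G$ is compactly generated, $\Gamma$ is finitely generated, and hence finitely presented. Fix a word metric $d$ on $\Gamma$, with balls $B_r(\gamma)$.

Choose a finite $N$-invariant set $D$ of vertices, so large that its pointwise stabiliser lies in $N$ and every ball of radius $1$ in $F$ lies in a $G$-translate of $D$. Put $D_\gamma=gD$, where $\pi(g)=\gamma$. There exists $r_1$ such that $D_\gamma\cap D_\delta=\emptyset$ whenever $d(\gamma,\delta)>r_1$. Let $A_\gamma$ be the permutation group induced by $N$ on $D_\gamma$. Then $N$ is a closed subgroup of $\prod_\gamma A_\gamma$, and $G$ acts on this product by conjugation.

\subsubsection*{Shifts and cocycles}
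More generally, let $(E_\gamma)_{\gamma\in\Gamma}$ be finite groups, and let $G$ act continuously on $\prod E_\gamma$ by automorphisms, with $gE_\gamma=E_{\pi(g)\gamma}$. A {\em shift} is a closed $G$-invariant subgroup $Q\leq\prod E_\gamma$. An equation holds {\em on} a set $X\subset\Gamma$ if it holds in each coordinate $\gamma\in X$.

\begin{definition}
We say that $Q$ has {\em finite type} if, for some $r$ (a {\em range} of $Q$), every element of $\prod E_\gamma$ which agrees on each ball of radius $r$ with an element of $Q$ belongs to $Q$.

An {\em $R$-cocycle} is a family of elements $c(\gamma,\delta)\in Q$, for $d(\gamma,\delta)\leq R$, such that
$$c(\gamma,\delta)c(\delta,\zeta)=c(\gamma,\zeta)\quad\textrm{on }B_R(\gamma)$$
whenever the three terms are defined. For $r\le R$, it is {\em $r$-trivial} if there exist $b(\gamma)\in Q$ such that $c(\gamma,\delta)b(\delta)=b(\gamma)$ on $B_r(\gamma)$ whenever $d(\gamma,\delta)\leq r$. We call $Q$ {\em acyclic} if for each $r$ there exists $R\geq r$ such that all $R$-cocycles are $r$-trivial.
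\end{definition}

We use the same terms when the index set is a subset of $\Gamma$ with the induced metric.

\begin{lemma}\label{lem:ext}
Let $Q\leq\prod E_\gamma$ be a shift, and let $E'_\gamma\trianglelefteq E_\gamma$ be a $G$-invariant family of normal subgroups. Let $Q'=Q\cap\prod E'_\gamma$, and let $Q''$ be the image of $Q$ in $\prod E_\gamma/E'_\gamma$. Suppose that $Q'$ is acyclic.
\begin{enumerate}
\item[(a)] If $Q$ has finite type, then so does $Q''$.
\item[(b)] If $Q''$ is acyclic, then so is $Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), let $r$ be a range of $Q$; in (b), let $r$ be given. Choose $R$ such that all $R$-cocycles in $Q'$ are $r$-trivial. By compactness and $G$-invariance, there exists $R'\geq 2R$ such that any element of $Q$ whose image in $Q''$ is trivial on $B_{R'}(\gamma)$ agrees on $B_{2R}(\gamma)$ with an element of $Q'$.

Suppose $c$ is an $R'$-cocycle in $Q$ such that each $c(\gamma,\delta)$ has trivial image on $B_{R'}(\gamma)$. Replacing its values by elements of $Q'$ as above gives an $R$-cocycle in $Q'$. Hence $c$ is $r$-trivial, with all $b(\gamma)\in Q'$.

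(a) Let $a\in\prod E_\gamma/E'_\gamma$ agree on $B_{2R'}(\gamma)$ with the image of some $q(\gamma)\in Q$, for each $\gamma$. Apply the last paragraph to $c(\gamma,\delta)=q(\gamma)^{-1}q(\delta)$. We obtain $b(\gamma)\in Q'$ with $q(\delta)b(\delta)=q(\gamma)b(\gamma)$ on $B_r(\gamma)$ whenever $d(\gamma,\delta)\leq r$. Let $q$ have the same $\delta$-coordinate as $q(\delta)b(\delta)$, for each $\delta$. Then $q=q(\gamma)b(\gamma)$ on $B_r(\gamma)$, so $q\in Q$; and the image of $q$ is $a$.

(b) Let $c$ be a cocycle in $Q$ of such large radius that its image in $Q''$ is $R'$-trivial. Lift the trivialising elements to $b_0(\gamma)\in Q$. By the above, the cocycle $b_0(\gamma)^{-1}c(\gamma,\delta)b_0(\delta)$ is $r$-trivial, and hence so is $c$.
\end{proof}

Choose a chief series $1=A_1^0<A_1^1<\cdots<A_1^m=A_1$. Conjugation by $G$ carries it to a well-defined chief series $(A_\gamma^i)_i$ of each $A_\gamma$. The next lemma is where coherence is used.

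\begin{lemma}\label{lem:chief}
Let $E_\gamma=A_\gamma^i/A_\gamma^{i-1}$. Then every shift $Q\leq\prod E_\gamma$ of finite type is acyclic.
\end{lemma}
\begin{proof}
We first make a reduction. Suppose that each $E_\gamma$ is a direct product of subgroups $E_{\gamma,C}$, and that $Q=\prod_C Q_C$ with $Q_C\leq\prod_{\gamma\in X_C}E_{\gamma,C}$ for some sets $X_C\subset\Gamma$. Suppose also that $G$ permutes the $Q_C$ transitively. We assert that it is enough to show that one $Q_C$ is acyclic over the index set $X_C$.

Indeed, let $c$ be a cocycle of large radius. For each $C$, its $C$-component $c_C$, restricted to $X_C$, is $5r$-trivial, say by $b_C$. If $d(\gamma,X_C)\leq2r$, choose a nearest point $\gamma_C\in X_C$ and let the $C$-component of $b(\gamma)$ be $c_C(\gamma,\gamma_C)b_C(\gamma_C)$; otherwise let it be $1$. If $d(\gamma,\delta)\leq r$ and $X_C$ meets $B_r(\gamma)$, then $\gamma_C$ and $\delta_C$ are defined and at distance at most $5r$. So on $B_r(\gamma)$ we have
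$$c_C(\gamma,\delta)c_C(\delta,\delta_C)b_C(\delta_C)=c_C(\gamma,\gamma_C)c_C(\gamma_C,\delta_C)b_C(\delta_C)=c_C(\gamma,\gamma_C)b_C(\gamma_C).$$
Thus $c$ is $r$-trivial, as asserted.

{\em Case 1: $E_1$ is Abelian.} Each $E_\gamma$ is then an irreducible $\F_pN$-module, for some prime $p$. Let $N_\gamma$ be the kernel of the action of $N$ on $E_\gamma$. Let $G_1$ be the normaliser of $N_1$ in $G$, and put $H=\pi(G_1)$ and $\tilde H=G_1/N_1$. The map $\tilde H\to H$ has finite kernel, so $\F_p\tilde H$ is coherent, by Fact \ref{fact:coherent}.

We have $N_\gamma=N_\delta$ if and only if $\gamma H=\delta H$, so modules $E_\gamma$ from different cosets of $H$ are non-isomorphic. The projection of $Q$ to any finite set of coordinates is the direct sum of its isotypic parts. As $Q$ is closed, it is therefore the product of its projections to the cosets of $H$. It suffices to treat the projection $Q_H$ to $H$.

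Embed $\prod_{\gamma\in H}E_\gamma$ equivariantly in $E_1^{\tilde H}$ by sending $q$ to the function $h\mapsto(h^{-1}q)_1$. The coordinate $q_\gamma$ corresponds to the restriction of this function to the finite fibre over $\gamma$. Since $Q$ has finite type, the image of $Q_H$ is defined by linear conditions of bounded range, so it equals $\ker\alpha$ for a local map $\alpha$. By coherence and Lemma \ref{lem:dual}(i), $\im\alpha=\ker\beta$ for a local map $\beta$. Let $\rho$ bound the ranges of $\alpha$ and $\beta$, measured in $\Gamma$.

Let $c$ be an $R$-cocycle in $\ker\alpha$, with $R\geq2\rho$. For $\gamma\in H$, let $e_\gamma\in E_1^{\tilde H}$ equal $c(\gamma,\zeta)$ over each $\zeta\in H\cap B_R(\gamma)$, and zero elsewhere. If $d(\gamma,\delta)\le R$, the cocycle identity gives
$$e_\gamma-e_\delta=c(\gamma,\delta)\quad\textrm{on }B_R(\gamma)\cap B_R(\delta).$$
Let $u$ equal $\alpha e_\delta$ over $\delta$, for each $\delta\in H$. Since $\alpha c(\gamma,\delta)=0$, we have $u=\alpha e_\gamma$ on $B_{R-\rho}(\gamma)$. Hence $\beta u=0$, so $u=\alpha e$ for some $e$. Now $\alpha(e_\gamma-e)$ vanishes on $B_{R-\rho}(\gamma)$. By compactness and equivariance, if $R$ is large in terms of $r$, then $e_\gamma-e$ agrees on $B_{2r}(\gamma)$ with some $b(\gamma)\in\ker\alpha$. These elements show that $c$ is $r$-trivial.

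{\em Case 2: $E_1$ is non-Abelian.} Each $E_\gamma$ is then a product of non-Abelian simple groups, which $N$ permutes transitively. The projection of $Q$ to $E_\gamma$ is $N$-invariant, so it is onto unless $Q=1$. A closed subdirect product of non-Abelian finite simple groups is a product of diagonal subgroups. Thus the set of all simple factors of all the $E_\gamma$ is partitioned into classes $C$, and $Q=\prod Q_C$, where $Q_C$ projects isomorphically to each factor in $C$.

The classes are blocks for the transitive action of $G$ on the simple factors, so the stabiliser of $C$ is transitive on $C$. Take a class $C$ containing a factor of $E_1$. It follows that the set of $\gamma$ such that $C$ contains a factor of $E_\gamma$ is a subgroup $H\leq\Gamma$. Let $r_0$ be a range of $Q$, and let $T=H\cap B_{2r_0}(1)$. Then $T$ generates $H$. Otherwise, we could take a non-trivial element of $Q_C$ and replace its coordinates outside $\langle T\rangle$ by $1$; the result would agree with an element of $Q$ on each ball of radius $r_0$, without lying in $Q$. So $H$ is finitely generated, and hence finitely presented.

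An element of $Q_C$ is determined by any one coordinate in $H$, so an $R$-cocycle in $Q_C$ satisfies the cocycle identity exactly. Take $R$ so large that each defining relation of $H$ in the generators $T$ traces a loop of diameter at most $R$, and that any two points of $H$ at distance at most $r$ are joined by a $T$-path of diameter at most $R$. Let $b(\gamma)$ be the product of the values of $c$ along a $T$-path from $\gamma$ to $1$. This is independent of the path, and it shows that $c$ is $r$-trivial.
\end{proof}

\begin{proposition}\label{prop:acyclic}
The shift $N\leq\prod A_\gamma$ is acyclic.
\end{proposition}
\begin{proof}
Suppose $(a_\gamma)\in\prod A_\gamma$ agrees on each ball of radius $r_1$ with an element of $N$. The permutations $a_\gamma$ agree on overlaps, as do their inverses, so they define an automorphism of $F$. It agrees on $D$ with an element of $N$, so it lies in $N$. Hence $N$ has finite type, and so does each $N^i=N\cap\prod A_\gamma^i$.

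The group $N^0$ is trivial. If $N^{i-1}$ is acyclic, then the image of $N^i$ in $\prod A^i_\gamma/A_\gamma^{i-1}$ has finite type by Lemma \ref{lem:ext}(a), and is acyclic by Lemma \ref{lem:chief}. So $N^i$ is acyclic, by Lemma \ref{lem:ext}(b).
\end{proof}

\subsubsection*{From cocycles to coverings}

\begin{proof}[Proof of Theorem \ref{thm:main}, (ii)$\Rightarrow$(i).]
Choose $R\geq r_1$ so large that all $R$-cocycles in $N$ are $r_1$-trivial, and that $\Gamma$ is presented by the generators $B_R(1)$ and the relations $\gamma\cdot\delta=\gamma\delta$ among them. Let $D^*=\bigcup_{\gamma\in B_{2R}(1)}D_\gamma$. Let $Y$ be connected and $r$-locally $F$, where $r$ is large in terms of the diameter of $D^*$. A {\em chart} is a rooted isomorphism from a ball of radius $r$ in $F$ onto a ball of radius $r$ in $Y$. We need two consequences of Fact \ref{fact:extend}, for $\gamma\in B_R(1)$.
\begin{enumerate}
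\item[(1)] If $\phi,\psi$ are charts centred in $D^*$, and $\psi=\phi n$ on $D_\gamma$ for some $n\in N$, then $\psi=\phi n'$ on $D^*$ for some $n'\in N$. Indeed, $\phi^{-1}\psi$ agrees on $D^*$ with an element of $G$, and this element lies in $N$ because it agrees with $n$ on $D_\gamma$.
\item[(2)] If $\phi$ is a chart centred in $D$, then some chart $\phi'$ centred in $D_\gamma$ agrees with $\phi$ on $D^*$. Indeed, take $u\in D_\gamma$ and a chart $\psi$ onto the ball about $\phi(u)$. Then $\psi^{-1}\phi$ agrees on $D^*$ with some $g\in G$, and we put $\phi'=\psi g$.
\end{enumerate}
Let $\Omega$ be the set of charts centred in $D$, where we identify $\phi$ and $\psi$ if $\psi=\phi n$ on $D$ for some $n\in N$. For $\gamma\in B_R(1)$, put $[\phi]\gamma=[\phi'g]$, where $\pi(g)=\gamma$ and $\phi'$ is as in (2). This is the class whose restriction to $D$ is $\phi g$. It is well defined by (1), and $([\phi]\gamma)\delta=[\phi](\gamma\delta)$ whenever $\gamma,\delta,\gamma\delta\in B_R(1)$. By the choice of $R$, we obtain a right action of $\Gamma$ on $\Omega$.

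Fix $\omega\in\Omega$. For each $\gamma$, choose a chart $\psi_\gamma$ in the class $\omega\gamma$ and a lift $g_\gamma\in G$ of $\gamma$, and put $\phi_\gamma=\psi_\gamma g_\gamma^{-1}$. This is a chart centred in $D_\gamma$. If $d(\gamma,\delta)\leq R$, then $\phi_\delta$ and $\phi_\gamma$ differ on $D_\delta$ by an element of $N$. By (1), there exists $c(\gamma,\delta)\in N$ with
$$\phi_\delta=\phi_\gamma c(\gamma,\delta)\quad\textrm{on }g_\gamma D^*.$$
Charts are injective and $N$ preserves each $D_\zeta$, so $c$ is an $R$-cocycle. Let $b$ witness its $r_1$-triviality. Then $\phi_\delta b(\delta)=\phi_\gamma b(\gamma)$ on $D_\gamma\cap D_\delta$ for all $\gamma,\delta$. Hence the restrictions of the maps $\phi_\gamma b(\gamma)$ to the sets $D_\gamma$ define a map $F\to Y$. Every ball of radius $1$ lies in some $D_\gamma$, so this is a covering map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, (i)$\Rightarrow$(ii).]
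Let $H$ be finitely generated, and let it map to $\Gamma$ with finite kernel. By Fact \ref{fact:colour}, we may work with coloured directed graphs. The coloured Cayley graph of $H$ is modelled on $\Gamma$. If it is rigid, then it covers the Cayley graph of the group defined by the relations of $H$ up to some fixed length. All relations of $H$ then hold in that group, so $H$ is finitely presented.

Now suppose that $\F_pH$ is not coherent. Let $\partial:(\F_p^a)^H\to(\F_p^b)^H$ be the transpose of a map whose kernel is not finitely generated. Write $\partial\nu(h)=\lambda\big((\nu(h\beta))_{\beta\in B}\big)$, where $B\ni1$ is finite and $\lambda$ is linear. For $\varepsilon\in(\F_p^b)^H$, form $F_\varepsilon$ from the coloured Cayley graph of $H$ by adding the following, using new colours.
\begin{itemize}
\item Vertices $(h,x)$ for $x\in\F_p^a$, with arcs $h\to(h,x)$, and arcs $(h,x)\to(h,x+e_i)$ coloured by $i$.
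\item Vertices $(h,y)$ for $y:B\to\F_p^a$ with $\lambda(y)=\varepsilon(h)$, with arcs $(h,y)\to(h\beta,y(\beta))$ coloured by $\beta\in B$.
\end{itemize}
The group $H$ acts on $F_0$ with finitely many orbits. After composing with an element of $H$, any covering map $F_0\to F_\varepsilon$ fixes $H$ pointwise. It then has the form $(h,x)\mapsto(h,x+\nu(h))$, and the vertices $(h,y)$ force $\partial\nu=\varepsilon$. Conversely, each such $\nu$ gives an isomorphism. So $\Aut(F_0)=\ker\partial\rtimes H$, and $F_0$ is modelled on $\Gamma$. Given $r$, take $\varepsilon\notin\im\partial$ as in Lemma \ref{lem:dual}(ii), with $\rho$ large. Then $F_\varepsilon$ is $r$-locally $F_0$ but is not covered by $F_0$, contrary to (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}.]
These groups are virtually torsion-free and graphically discrete \cite{Tro,BFS,MSSW}. So each Cayley graph of $\Gamma$ is modelled on a group commensurable with $\Gamma$, and by Fact \ref{fact:coherent} it suffices to show that $\Gamma$ is fully coherent.

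The finitely generated subgroups of $\Gamma$ are virtually nilpotent, or are virtually fundamental groups of compact manifolds of dimension at most $3$. Such groups are finitely presented, residually finite and good in Serre's sense, so their extensions with finite kernel are residually finite (see \cite{AFW} and \cite[\S I.2.6]{Ser}). Hence any finitely generated group mapping to $\Gamma$ with finite kernel is finitely presented, and virtually embeds in $\Gamma$.

It remains to see that $\F_p\Gamma$ is coherent. It is Noetherian if $\Gamma$ is virtually nilpotent. Surface groups split over $\Z$ with free vertex groups, so their group algebras are coherent by \cite{Abe}. Non-uniform lattices in $\PSL(2,\mathbb{C})$ are virtually free-by-cyclic (see \cite{AFW}), and group algebras of free-by-cyclic groups are coherent \cite{JL,KL}.
\end{proof}

\section{Proof of the `incoherence' proposition}

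In this section, $\Gamma=\SL(3,\Z)$. We build a complex of free $k\Gamma$-modules depending on a parameter $t$. Its first map is injective when $t$ is invertible, but has a non-zero power series in its kernel. Truncating this series will show that a certain kernel is not finitely generated.

\subsubsection*{Two configurations of points and lines}

\begin{lemma}\label{lem:delta}
There is a finite bipartite graph $\Delta$ on $V=V_0\sqcup V_1$, where $V_0$ is a set of points and $V_1$ a set of lines of the rational projective plane, such that $|V|\ge2$, every edge joins a point to a line through it, and every non-empty $S\subset V$ with $|S|\leq|V|/2$ sends more than $15|S|$ edges to $V\setminus S$.
\end{lemma}
\begin{proof}
The incidence graph of the points $[m]\times[2m^2]$ and the lines $y=ax+b$, with $(a,b)\in[m]\times[m^2]$, has $3m^3$ vertices and $m^4$ edges. If no induced subgraph is suitable, we can split the graph repeatedly until only single vertices remain, each time cutting at most $15$ edges per vertex of the smaller part. This gives $m^4\leq45m^3\log_2(3m^3)$, which is false for large $m$.
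\end{proof}

Fix such a graph, and write $\Delta(s)$ for the set of neighbours of $s$. Note that $|\Delta(s)|>15$.

\begin{lemma}\label{lem:config}
For every $q$, there are a finite set $\mathcal{P}\subset\Q^2$ of points with distinct abscissae, a finite set $\mathcal{L}$ of non-vertical rational lines with distinct slopes, and a $q$-colouring $c$ of $\mathcal{P}\cup\mathcal{L}$, such that the following holds. For any colours $a,b$, the incidence graph between the lines of colour $a$ and the points of colour $b$ is connected, and both its classes are non-empty.
\end{lemma}
\begin{proof}
Colour the points and the axis-parallel lines of $[m]^m$ independently at random. Their incidence graph is $m$-regular. The probability that a given vertex has no neighbour of a given colour is $(1-1/q)^m$.

Let $P,P'$ be distinct points which differ in at most three coordinates. They are joined by $m-3$ internally disjoint paths of length at most $10$: change a coordinate in which they agree, correct the differing coordinates one at a time, and change the first coordinate back. Given $a,b$, the probability that none of these paths has all its lines coloured $a$ and all its interior points coloured $b$ is at most $(1-q^{-9})^{m-3}$.

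Each of these events is independent of all but polynomially many (in $m$) of the others. By the Lov\'asz Local Lemma, for large $m$ some colouring avoids them all. Given two points of colour $b$, join them by a sequence of points in which consecutive terms differ in one coordinate, and replace each interior term by a point of colour $b$ on a line through it. Consecutive terms now differ in at most three coordinates, so the required connectivity holds. Finally, map the configuration to the plane by a generic rational projective map.
\end{proof}

We apply the lemma with the subsets of $V$ as colours. In particular, every line contains points of all colours, and every point lies on lines of all colours. Write $\alpha(P)$ for the abscissa of a point and $m(L)$ for the slope of a line. Let $\mathcal{A}\subset\Q$ be a finite set containing all differences of abscissae of points which lie in $\mathcal{P}$ or on two lines of $\mathcal{L}$, and all differences of slopes of lines which lie in $\mathcal{L}$ or join two points of $\mathcal{P}$. We take $\mathcal{A}=-\mathcal{A}$.

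\subsubsection*{Transvections and heights}
We represent points of the projective plane by column vectors, and lines by row vectors. For each $s\in V$ we choose a rational matrix $X_s=v_s\varphi_s$ of rank one, with $\varphi_s(v_s)=0$. If $s\in V_0$ then $v_s$ represents $s$, and if $s\in V_1$ then $\varphi_s$ represents $s$.

Let $s\in V_0$ have distinct neighbours $s_1,s_2,s_3$. Write $X_s=v\psi$ and $X_{s_i}=q_i\varphi_i$, so that $\psi(v)=\varphi_i(v)=\varphi_i(q_i)=0$. We require the following.
\begin{enumerate}
\item[(G1)] $\psi(q_i)\neq0$. (Thus $v$ and $q_i$ span $\ker\varphi_i$, and $\psi$ is not proportional to $\varphi_i$.)
\item[(G2)] There are no real $\ell$, $\tau$ and $a_1,a_2,a_3\in\mathcal{A}$ such that $\ell+a_i\tau\psi$ is a non-zero multiple of $\varphi_i$ for $i=1,2,3$.
\item[(G3)] For all non-zero $a_i',b_i\in\mathcal{A}$, the three row vectors $a_i'b_i\psi(q_i)\varphi_i$ do not lie on an affine line.
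\end{enumerate}
For $s\in V_1$ we require the same of the transposed matrices. A generic choice of the free directions gives (G1) and (G2), since a failure of (G2) forces $(\varphi_1,\varphi_2,\varphi_3,\psi)$ to have the same cross-ratio as $(a_1,a_2,a_3,\infty)$. As the $\varphi_i$ are pairwise independent, we then obtain (G3) by rescaling the matrices $X_s$ generically.

Put $x_s(a)=I+NaX_s$, where $N$ is a large integer, chosen so that $x_s(a)\in\Gamma$ for all $a\in\mathcal{A}$. A {\em flag} is a pair $\xi=(\ell,p)$ consisting of a non-zero real row and a non-zero real column, with $\ell(p)=0$. Put $\xi g=(\ell g,g^{-1}p)$ and $|\xi|=|\ell||p|$.

\begin{lemma}\label{lem:height}
If $N$ is large enough, then for every $s\in V$ and every flag $\xi$, all but at most five $s'\in\Delta(s)$ have the following property. For all $a,b,a'\in\mathcal{A}$ with $b\neq0$,
$$|\xi x_s(a)x_{s'}(b)x_s(a')|>\begin{cases}|\xi|&\textrm{if }a'\neq0,\\ |\xi x_s(a)|&\textrm{if }a'=0.\end{cases}$$
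\end{lemma}
\begin{proof}
Suppose not. Then there are a sequence $N\to\infty$, flags $\xi=(\ell,p)$ depending on $N$, a fixed vertex $s$, and six fixed neighbours $s_i$ with fixed triples $(a_i,b_i,a_i')$ for which the inequality fails. The automorphism $g\mapsto(g^{\top})^{-1}$ exchanges the roles of $V_0$ and $V_1$, so we may assume that $s\in V_0$. We use the notation above, and pass to a subsequence along which all the directions and bounded quantities below converge. Put
$$(\ell_i,p_i)=\xi x_s(a_i)=\big(\ell+Na_i\ell(v)\psi,\ p-Na_i\psi(p)v\big).$$
Write $p=\lambda v+\bar p$ with $\bar p$ orthogonal to $v$, and let $\mu=\max(|\lambda|,N^2|\bar p|)$. We discard three kinds of index.

First, {\em the direction of $\ell_i$ tends to that of $\varphi_i$ for at most two $i$.} To see this, scale $\ell$ so that $\max(|\ell|,N|\ell(v)|)=1$, and let $\ell\to\ell_\infty$ and $N\ell(v)\to\tau$. Then $\ell_i\to\ell_\infty+a_i\tau\psi$. Three such indices would have distinct $a_i$. If one of their limits were zero, the other two would be non-zero multiples of $\psi$, contrary to (G1). If none were zero, (G2) would fail.

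Second, {\em the direction of $p_i$ tends to that of $q_i$ for at most one $i$.} Indeed, the $p_i$ are all equal modulo $v$, while the $q_i$ are pairwise independent modulo $v$.

Third, {\em at most two $i$ satisfy $a_i'\neq0$ and $\lambda+N^2a_i'b_i\psi(q_i)\varphi_i(p)=o(\mu)$.} Indeed, $(\lambda,N^2\bar p)/\mu$ tends to some $(\Lambda,P)\neq(0,0)$, and three equations $\Lambda+a_i'b_i\psi(q_i)\varphi_i(P)=0$ would contradict (G3).

Take an index $i$ of none of these kinds. Write $(\ell',p')=(\ell_i,p_i)$, and drop the other subscripts $i$.

{\em Case 1: $a'=0$.} Scale so that $|\ell'|=|p'|=1$. Since the limit of $\ell'$ is not proportional to $\varphi$, and that of $p'$ is not proportional to $q$, we have
$$|\ell'+Nb\ell'(q)\varphi|\gtrsim1+N|\ell'(q)|,\qquad|p'-Nb\varphi(p')q|\gtrsim1+N|\varphi(p')|.$$
The quantities $\ell'(q)$ and $\varphi(p')$ cannot both tend to zero, as two distinct lines cannot share two distinct points. So $|(\ell',p')x_{s_i}(b)|\to\infty$, a contradiction.

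{\em Case 2: $a'\neq0$.} Let $h=x_s(a)x_{s_i}(b)x_s(a')$. Using $\varphi(v)=\psi(v)=0$, we compute
$$\ell h=\ell'+Nb\ell'(q)\varphi+Na'\ell'(v)\psi,\qquad h^{-1}p=\big(\lambda+N^2a'b\psi(q)\varphi(p)\big)v+O(N|\bar p|).$$
The limiting direction of $\ell'$ does not vanish on both $v$ and $q$, so $|\ell h|\gtrsim N|\ell'|$. Also $|h^{-1}p|\gtrsim\mu$, as our index is not of the third kind. Thus $|\xi h|\gtrsim N|\ell'|\mu$.

On the other hand, $\ell'(p')=0$ and $p'=\lambda v+O(N|\bar p|)$ give $|\ell'(v)||\lambda|\lesssim N|\ell'||\bar p|$. Since $\ell=\ell'-Na\ell'(v)\psi$, it follows that
$$|\xi|\lesssim|\ell'||p|+N|\ell'(v)|(|\lambda|+|\bar p|)\lesssim|\ell'|\mu.$$
So $|\xi h|/|\xi|\to\infty$, again a contradiction.
\end{proof}

Fix such an $N$. Define the {\em height} of $g\in\Gamma$ to be $\eta(g)=\max_i|\xi_ig|$, where $\xi_i=(e_i^{\top},e_{i+1})$ for $i\in\Z/3\Z$. It is at least the norm of each row of $g$, so only finitely many elements lie below any given height. Applying Lemma \ref{lem:height} to the three flags $\xi_ig$, we see that for each $g$ and $s$, all but at most $15$ neighbours $s'$ of $s$ satisfy
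\begin{equation}\label{eq:eta}
\eta\big(gx_s(a)x_{s'}(b)x_s(a')\big)>\begin{cases}\eta(g)&\textrm{if }a'\neq0,\\ \eta(gx_s(a))&\textrm{if }a'=0,\end{cases}
\end{equation}
for all $a,b,a'\in\mathcal{A}$ with $b\neq0$.

\subsubsection*{A complex with a parameter}
A {\em chamber} is a tuple $\omega=(g,P,L,\sigma)$, where $g\in\Gamma$, $P\in\mathcal{P}$, $L\in\mathcal{L}$, $P\in L$ and $\sigma\subset V$. Its height is $\eta(g)$. Write $+$ for symmetric difference of subsets of $V$, and put $c_s(z)=c(z)\setminus\Delta(s)$. The {\em panel of type $s$} through $\omega$, denoted $\lambda_s(\omega)$, is
\begin{align*}
&\big\{\big(gx_s(\alpha(P')-\alpha(P)),\,P',\,L,\,\sigma+c_s(P)+c_s(P')\big):\ P'\in\mathcal{P},\ P'\in L\big\}&&\textrm{if }s\in V_0,\\
&\big\{\big(gx_s(m(L')-m(L)),\,P,\,L',\,\sigma+c_s(L)+c_s(L')\big):\ L'\in\mathcal{L},\ P\in L'\big\}&&\textrm{if }s\in V_1.
\end{align*}
The panels of type $s$ partition the chambers, and $\sigma\cap\Delta(s)$ is constant on each of them. For an edge $ss'$ of $\Delta$, a {\em residue of type $ss'$} is a class of the equivalence relation generated by the panels of types $s$ and $s'$.

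Residues are finite. Indeed, let $s\in V_0$ and $s'\in V_1$, so that $X_{s'}X_s=0$. For any rational point $P=(\alpha,\beta)$ on a line $L$ of rational slope $m$, put
$$\pi(P,L)=I+N\alpha X_s+NmX_{s'}+N^2(m\alpha-\beta)X_sX_{s'}.$$
Moving $P$ along $L$ by $a$ in abscissa multiplies $\pi(P,L)$ on the right by $x_s(a)$. Turning $L$ about $P$ by $b$ in slope multiplies it on the right by $x_{s'}(b)$. Hence a residue consists of the chambers
\begin{equation}\label{eq:residue}
\big(g_0\pi(P,L),\,P,\,L,\,\sigma_0+c_s(P)+c_{s'}(L)\big)
\end{equation}
for some fixed rational matrix $g_0$ and set $\sigma_0$, with exactly one chamber for each incident pair in $\mathcal{P}\times\mathcal{L}$.

Order the chambers by height, breaking ties arbitrarily. We say that a panel or residue is {\em born} at its least chamber. Let $\Delta_\omega$ be the subgraph of $\Delta$ formed by the types of the panels and residues born at $\omega$.

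\begin{claim}\label{claim:connected}
For every chamber $\omega$, the graph $\Delta_\omega$ is non-empty and connected.
\end{claim}
\begin{proof}
Let $\omega=(g,P,L,\sigma)$. Taking $a=a'=0$ in (\ref{eq:eta}) shows that some panel is born at $\omega$.

Suppose that $\lambda_s(\omega)$ is born at $\omega$ and that $s'$ satisfies (\ref{eq:eta}). Assume first that $s\in V_0$. Let $(g',P',L',\sigma')$ lie in the residue of type $ss'$ through $\omega$, with $L'\neq L$. Passing from $(P,L)$ to $(P',L')$ through the point $L\cap L'$, we obtain $g'=gx_s(a)x_{s'}(b)x_s(a')$ with $a,b,a'\in\mathcal{A}$ and $b\neq0$. If $a'=0$, then $P'\in L$, so $gx_s(a)$ is the first entry of a chamber of $\lambda_s(\omega)$ and has height at least $\eta(g)$. So in either case, (\ref{eq:eta}) gives $\eta(g')>\eta(g)$, and the residue is born at $\omega$. If $s\in V_1$, the same argument applies, using the line through $P$ and $P'$.

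Thus each vertex of $\Delta_\omega$ keeps all but at most $15$ of its edges in $\Delta$. By Lemma \ref{lem:delta}, every component of $\Delta_\omega$ has more than $|V|/2$ vertices, so there is only one.
\end{proof}

Let $C^0$, $C^1$ and $C^2$ be the $k$-vector spaces whose bases are the chambers, the panels and the residues respectively (each panel or residue being labelled by its type). Under left multiplication, they are finitely generated free $k\Gamma$-modules. Put $w_s(\omega)=1$ if $s\in\sigma$, and $w_s(\omega)=t$ otherwise. If $s'\in\Delta(s)$, then $w_{s'}$ is constant on each panel $\lambda$ of type $s$. Let $\epsilon_s=1$ on $V_0$ and $\epsilon_s=-1$ on $V_1$, and define
$$A\omega=\sum_{s\in V}w_s(\omega)\,\lambda_s(\omega),\qquad B\lambda=\epsilon_s\sum_{s'\in\Delta(s)}w_{s'}(\lambda)\,\Pi_{ss'}(\lambda),$$
where $\Pi_{ss'}(\lambda)$ is the residue of type $ss'$ containing $\lambda$. The two contributions to each residue cancel, so $BA=0$. Write $A=A_0+tA_1$ and $B=B_0+tB_1$, where the $A_i:C^0\to C^1$ and $B_i:C^1\to C^2$ are $k\Gamma$-linear.

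\begin{claim}\label{claim:generic}
The sequence $0\to C^0[t^{\pm1}]\xrightarrow{A}C^1[t^{\pm1}]\xrightarrow{B}C^2[t^{\pm1}]$ is exact.
\end{claim}
\begin{proof}
If $f\neq0$, let $\omega$ be the greatest chamber in its support. A panel born at $\omega$ has a non-zero coefficient in $Af$, so $A$ is injective.

Now let $Be=0$ with $e\neq0$, and let $\omega$ be the greatest chamber at which a panel in the support of $e$ is born. For a vertex $s$ of $\Delta_\omega$, write the coefficient of $\lambda_s(\omega)$ in $e$ as $w_s(\omega)e_s$. Consider a residue of type $ss'$ born at $\omega$. Its panels not containing $\omega$ are born later, so its coefficient in $Be$ is $\pm w_s(\omega)w_{s'}(\omega)(e_s-e_{s'})$. By Claim \ref{claim:connected}, the $e_s$ therefore have a common value $u$. All panels in the support of $e-uA\omega$ are born before $\omega$. Only finitely many chambers precede $\omega$, so $e\in\im A$ by induction.
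\end{proof}

\begin{claim}\label{claim:zero}
We have $\ker B_0=\im A_0$.
\end{claim}
\begin{proof}
Clearly $B_0A_0=0$. We work modulo $\im A_0$, noting that $A_0\omega=\sum_{s\in\sigma}\lambda_s(\omega)$. For a panel $\lambda$ of type $s$, let $\kappa(\lambda)=\sigma\cap\Delta(s)$. Call $\lambda$ {\em simple} if $|\kappa(\lambda)|=1$. Since all colours occur along $\lambda$, it contains a chamber $\omega$ with $\sigma=\kappa(\lambda)\cup\{s\}$. Hence $\lambda\equiv-\sum_{s'\in\kappa(\lambda)}\lambda_{s'}(\omega)$, and the panels on the right are simple, as $\Delta$ is bipartite. So every element of $C^1$ is congruent to a combination of simple panels, and $\lambda\equiv0$ if $\kappa(\lambda)=\emptyset$.

If $\kappa(\lambda)=\{s'\}$, then $B_0(\epsilon_s\lambda)=\Pi_{ss'}(\lambda)$; we say that $\lambda$ {\em belongs to} this residue. It suffices to show that the signed panels $\epsilon_s\lambda$ belonging to any one residue are all congruent.

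Consider the residue (\ref{eq:residue}). Its panels of type $s$ correspond to the lines $L$, and those of type $s'$ to the points $P$. As $\Delta(s)$ and $\Delta(s')$ are disjoint, these panels belong to the residue precisely when
$$(\sigma_0+c(L))\cap\Delta(s)=\{s'\},\quad\textrm{respectively}\quad(\sigma_0+c(P))\cap\Delta(s')=\{s\}.$$
Call such line colours and point colours {\em admissible}. Let $W=V\setminus(\Delta(s)\cup\Delta(s'))$; admissibility puts no condition on the part of a colour which lies in $W$. If $P\in L$ and the colours $a=c(L)$ and $b=c(P)$ are admissible, then the chamber over $(P,L)$ has
$$\sigma=\{s,s'\}\cup\big((\sigma_0+a+b)\cap W\big).$$
Call $a$ and $b$ {\em compatible} if $|(\sigma_0+a+b)\cap W|\leq1$. In that case any third element $u\in\sigma$ has $\kappa(\lambda_u(\omega))=\emptyset$, so $\lambda_s(\omega)\equiv-\lambda_{s'}(\omega)$. By Lemma \ref{lem:config}, all the signed panels given by lines of colour $a$ and points of colour $b$ are then congruent.

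Finally, the compatibility graph on admissible colours is connected. Indeed, each point colour is compatible with some line colour, and two line colours which differ in at most one element of $W$ are compatible with a common point colour.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ring}.]
Let $Z$ be the kernel of $(B_0,B_1):C^1\to C^2\oplus C^2$. Let $f_0$ be a chamber with $\sigma=\emptyset$, so that $A_0f_0=0$. We construct $f_1,f_2,\ldots\in C^0$ such that
$$A(f_0+tf_1+\cdots+t^nf_n)=t^{n+1}A_1f_n\qquad(n\geq0).$$
If this holds for $n$, then $BA=0$ gives $A_1f_n\in Z$. By Claim \ref{claim:zero}, we can choose $f_{n+1}$ with $A_0f_{n+1}=-A_1f_n$, and then it holds for $n+1$.

By Claim \ref{claim:generic}, $A^{-1}$ defines a $k\Gamma$-linear map $Z\to C^0[t^{\pm1}]$. If $Z$ were finitely generated, only finitely many powers of $t$ would occur in its image. But $A^{-1}(A_1f_n)$ contains the term $t^{-n-1}f_0$, for every $n$. So $Z$ is not finitely generated.
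\end{proof}

\section{Proof of the `flexibility' theorem}

Let $\Gamma\leq\PSL(n,\Z)$ have finite index, where $n\geq3$, and let $K\leq\Gamma$ be a Klein four-group. Put $R=\F_2\Gamma$; this ring is not coherent, by Proposition \ref{prop:ring} and Fact \ref{fact:coherent}. The non-rigid graphs of section 3 have many vertices for each group element. In a Cayley graph, we can only afford one equation in three variables for each coset of $K$. We first put our linear system into this form.

\subsubsection*{Generic elements}
The following lemma is a standard application of ping-pong.

\begin{lemma}\label{lem:pingpong}
For every finite $B\subset\Gamma$ and every $m$, there exist $w_1,\ldots,w_m\in\Gamma$ such that
$$\beta_0w_{j_1}^{\epsilon_1}\beta_1\cdots w_{j_l}^{\epsilon_l}\beta_l\neq1\qquad(l\geq1,\ \beta_i\in B\cup\{1\},\ \epsilon_i=\pm1),$$
provided that the word contains no subword $w_j^{\epsilon}\,1\,w_j^{-\epsilon}$.
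\end{lemma}
\begin{proof}
Take $w\in\Gamma$ given by a hyperbolic $2\times2$ block and an identity block. Let $w_1,\ldots,w_m$ be conjugates of $w$, and let $p_j^\epsilon$ and $H_j^\epsilon$ be the attracting point and the repelling hyperplane of $w_j^\epsilon$ in real projective space. We ask that $\beta p_{j'}^{\epsilon'}\notin H_j^\epsilon$ for all $\beta\in B\cup\{1\}$, unless $\beta=1$, $j=j'$ and $\epsilon=-\epsilon'$.

Each of these is a non-empty Zariski-open condition on the conjugating matrices. (When $j=j'$ and $\epsilon=-\epsilon'$, the point lies on the hyperplane, but a projective map which sends each point into every hyperplane through it is trivial.) As $\Gamma$ is Zariski-dense, we can satisfy them all. Choose a point $x$, different from all the $\beta p_j^\epsilon$, such that no $\beta x$ lies on any $H_j^\epsilon$. After replacing the $w_j$ by high powers, every word as above maps $x$ close to $\beta_0p_{j_1}^{\epsilon_1}$, and so does not fix $x$.
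\end{proof}

We call such elements {\em generic}; the set $B$ is always taken large enough for the purpose at hand. In particular, we can arrange that any finite list of equations holds in $\Gamma$ only where it holds in the free product of $\Gamma$ with the free group on the $w_j$.

\subsubsection*{Folding the linear system}
Let $K^*=\Hom(K,\F_2)$, with basis $a,b$. Let $\Gamma$ act on $\F_2[\Gamma/K]\otimes K^*$ through the first factor.

\begin{lemma}\label{lem:fold}
There exist $s_1,\ldots,s_l\in\Gamma$ and non-zero $u_i,u_i'\in K^*$ with the following properties.
\begin{enumerate}
\item[(i)] The elements $K\otimes u_i+s_iK\otimes u_i'$ generate a submodule of $\F_2[\Gamma/K]\otimes K^*$ which is not finitely presented.
\item[(ii)] The $32l$ elements $\kappa s_i^{\pm1}\kappa'$, with $\kappa,\kappa'\in K$, are distinct and lie outside $K$.
\item[(iii)] Both $a$ and $b$ occur among the $u_i,u_i'$.
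\end{enumerate}
\end{lemma}
\begin{proof}
By a {\em system} we mean a finite presentation of an $R$-module $M$ with generators $a_j,b_j$ ($j\in[m]$), in which every relation has the form $u=\gamma u'$, where $\gamma\in\Gamma$ and each of $u,u'$ lies in one of the {\em triples} $\{a_j,b_j,a_j+b_j\}$. We also require a homomorphism $\mu:M\to R$ which is non-zero on every member of every triple.

Let $J_0\leq R^d$ be finitely generated but not finitely presented; we may take $d$ odd. Let $\mu:R^d\oplus R\to R$ be the projection, and $z=(0,1)$. Choose a basis of $R^d\oplus R$ which contains $z$ and is mapped by $\mu$ to distinct elements of $\Gamma$. Pairing up its members gives a system with no relations.

Suppose $x,x'$ are members of triples, $\gamma,\gamma'\in\Gamma$, and $\mu(\gamma x+\gamma'x')\neq0$. Then we may add a triple whose two generators are set equal to $\gamma x$ and $\gamma'x'$, without changing the module. In this way, any $y\notin\ker\mu$ can be made a member of a triple. Indeed, write $y$ as a sum of translates of basis elements, and choose $\gamma\in\Gamma$ different from the $\mu$-images of all the partial sums. Starting from $\gamma z$, add the summands one at a time, and finally add $\gamma z$ again. Do this for $y=z+\rho$, for each $\rho$ in a finite generating set of $J_0$, and impose the relations $z+\rho=z$. We obtain a system presenting $R^d/J_0\oplus R$.

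Next, replace each relation $u=\gamma u'$ by the three relations $u=a_j$, $a_j=b_{j'}$ and $b_{j'}=\gamma u'$, using two new triples $j,j'$. This adds a free summand with basis $b_j,a_{j'}$, to which $\mu$ extends as required. Now each relation joins two different triples, and no two relations join the same pair. Let $J\leq R^{2m}$ be the module of relations. By Schanuel's lemma, $J$ is not finitely presented.

Take generic $w_1,\ldots,w_m$, and define $\theta:R^{2m}\to\F_2[\Gamma/K]\otimes K^*$ by $\theta(a_j)=w_jK\otimes a$ and $\theta(b_j)=w_jK\otimes b$. We assert that $\theta$ is injective on $J$. Suppose that $0\neq e\in J\cap\ker\theta$. Write $e=\sum_{(g,j)\in I}gu_{g,j}$, where $I\subset\Gamma\times[m]$ is finite and $u_{g,j}$ is in the $j$th triple. Since $\theta(e)=0$, each $(g,j)\in I$ has a partner $(g',j')\neq(g,j)$ in $I$ with $g'=gw_j\kappa w_{j'}^{-1}$ for some $\kappa\in K$. Since $\mu(e)=0$ and $\mu(u_{g,j})\neq0$, it also has a partner $(g',j')\neq(g,j)$ in $I$ with $g'=g\beta$, where $\beta$ lies in a finite set depending only on the system. Follow the two kinds of partner alternately until we close up a cycle. We find that a non-empty product of terms $w_j\kappa w_{j'}^{-1}\beta$ equals $1$. No cancellation occurs in this word, because partners are distinct. This contradicts Lemma \ref{lem:pingpong}.

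So $\theta(J)$ is not finitely presented. A relation $u=\gamma u'$ between the triples $j$ and $j'$ is mapped to a translate of an element $K\otimes u_i+s_iK\otimes u_i'$, where $s_i=w_j^{-1}\gamma w_{j'}$. This gives (i). Property (ii) follows from genericity, since $j\ne j'$ and the pairs $\{j,j'\}$ are distinct, and (iii) holds by construction.
\end{proof}

By (i), Lemma \ref{lem:dual}(ii) applies to the map
$$\partial:K^{\Gamma/K}\to\F_2^{\Gamma\times[l]},\qquad\partial\nu(g,i)=u_i(\nu(gK))+u_i'(\nu(gs_iK)).$$

\subsubsection*{The Cayley graph}
Let $T=KTK=T^{-1}$ be a finite generating set of $\Gamma$, disjoint from $K$ and from the sets $Ks_i^{\pm1}K$; we choose it below. For $\varepsilon\in\F_2^{\Gamma\times[l]}$, let $F_\varepsilon$ be the graph with vertex-set $\Gamma$, whose edges are the pairs $\{g,g\tau\}$ with $\tau\in T$, together with the {\em links}
$$\{g\kappa,\,gs_i\kappa'\},\quad\textrm{where }\kappa,\kappa'\in K\textrm{ and }u_i(\kappa)+u_i'(\kappa')=\varepsilon(g,i).$$
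By (ii), different pairs $(g,i)$ give links between different pairs of cosets. The graph $F_0$ is connected and invariant under left multiplication, so it is a Cayley graph of $\Gamma$. The permutation $g\mapsto g\nu(gK)$ carries $F_\varepsilon$ to $F_{\varepsilon+\partial\nu}$. Hence $F_\varepsilon$ is $r$-locally $F_0$ if $\varepsilon$ agrees with an element of $\im\partial$ on each ball of sufficiently large radius.

We use $T$ to rule out other isomorphisms. The {\em type} of a pair $(g,h)$, or of $(gK,hK)$, is the set $K(g^{-1}h)^{\pm1}K$. Let $\Sigma$ be a finite symmetric generating set of $\Gamma$ consisting of elements of infinite order. (Given any generators $\sigma$, we may use a generic $w$ and the products $\sigma w$.) Let $y$ be generic. Call the types $K\tau^{\pm1}K$ with
$$\tau\in\{1,\ y\}\cup\{\sigma,\ y^{-1}\sigma,\ y^{-1}\sigma y:\ \sigma\in\Sigma\}$$
{\em marked}.

\begin{claim}\label{claim:countable}
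Only countably many permutations of $\Gamma/K$ preserve the set of pairs of each marked type.
\end{claim}
\begin{proof}
Suppose such a permutation fixes $K$ and $yK$, and let $\sigma\in\Sigma$. If it maps $\sigma K$ to $hK$, then $h\in K\sigma^{\pm1}K$ and $y^{-1}h\in K(y^{-1}\sigma)^{\pm1}K$. By genericity of $y$, we get $hK=\sigma K$. If it maps $\sigma yK$ to $hK$, then $h=\sigma\kappa y^{\pm1}\kappa'$ for some $\kappa,\kappa'\in K$, and $y^{-1}h\in Ky^{-1}\sigma^{\pm1}yK$. By genericity, the exponent of $y$ in $h$ is $+1$, and $\sigma\kappa=\sigma^{\pm1}$. As $\sigma$ has infinite order, $\kappa=1$, so $hK=\sigma yK$.

The same argument applies at each translate $(gK,gyK)$, so the permutation is the identity. Hence each permutation in the claim is determined by the images of $K$ and $yK$.
\end{proof}

\begin{claim}\label{claim:mark}
We can choose $T$ so that the number of common neighbours of two distinct vertices of $F_\varepsilon$ determines, independently of $\varepsilon$, whether their type is marked and which marked type it is, and so that this number is positive for marked types.
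\end{claim}
\begin{proof}
Let $\tau_1,\ldots,\tau_e$ represent the distinct marked types, with $\tau_e=1$. Put $C=64(l+1)$, and choose integers with $m_1>C$ and $m_{i+1}>64m_i+C$. Take generic elements $z_{ij}$, for $i\in[e]$ and $j\in[m_i]$, and let
$$T=\bigcup_{i,j}K\{z_{ij},\,z_{ij}^{-1}\tau_i\}^{\pm1}K.$$
This set generates $\Gamma$, and it is disjoint from $K$ and the $Ks_i^{\pm1}K$. Each $z_{ij}$ occurs in at most $64$ of its elements.

Consider two vertices $h$ and $hg$, with $g\ne1$. At most $64l$ of their common neighbours involve a link. The others correspond to factorisations of $g$ as a product of two elements of $T$, and by genericity we may compare these in the free product. If the two letters $z_{ij}$ do not cancel, then they are determined by $g$, so there are at most $64$ factorisations, and the type is not marked. If they cancel, then $g\in K$ or $g\in K\tau_i^{\pm1}K$. Conversely, if $g\in K\tau_i^{\pm1}K$, then each $z_{ij}$ gives at least one factorisation.

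So the number of common neighbours is at most $C$ for an unmarked type, lies in $[m_i,64m_i+C]$ for the type of $\tau_i$ with $i<e$, and is at least $m_e$ for the type of $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:psl}.]
Suppose that $F_0$ covers every connected graph which is $r$-locally $F_0$, where $r\geq3$. By Lemma \ref{lem:dual}(ii), there are uncountably many $\varepsilon$, distinct modulo $\im\partial$, for which there is a covering map $f_\varepsilon:F_0\to F_\varepsilon$ and $F_\varepsilon$ is $r$-locally $F_0$.

By Fact \ref{fact:self}, $f_\varepsilon$ is injective on balls of radius $3$. It therefore preserves the number of common neighbours of two vertices at distance at most $2$. By Claim \ref{claim:mark}, two such vertices lie in the same coset of $K$ if and only if their images do. In particular, $f_\varepsilon$ maps each coset bijectively onto a coset.

Let $X$ be the graph on $\Gamma/K$ in which two cosets are adjacent if some edge of $F_\varepsilon$ joins them. It is vertex-transitive and independent of $\varepsilon$. Each vertex of a coset has a neighbour in every adjacent coset, so $f_\varepsilon$ induces a covering map $\bar f_\varepsilon:X\to X$. By Fact \ref{fact:self}, this map is bijective. Hence $f_\varepsilon$ is an isomorphism, and $\bar f_\varepsilon$ preserves the marked types.

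By Claim \ref{claim:countable}, two of our elements $\varepsilon\neq\varepsilon'$ have $\bar f_\varepsilon=\bar f_{\varepsilon'}$. Then $f=f_{\varepsilon'}f_\varepsilon^{-1}$ is an isomorphism $F_\varepsilon\to F_{\varepsilon'}$ which maps every coset $gK$ to itself. By Lemma \ref{lem:fold}(iii), the partitions of $gK$ into cosets of $\ker a$ and of $\ker b$ can be read off from its links to two fixed cosets. So $f$ preserves both partitions, and therefore acts on $gK$ as right multiplication by some $\nu(gK)\in K$. It follows that $\varepsilon'=\varepsilon+\partial\nu$, a contradiction.
\end{proof}

\section{Conclusion and related problems}
Theorem \ref{thm:main} identifies the obstruction to local-to-global rigidity when the automorphism group is discrete modulo a compact normal subgroup. It says nothing about other graphs, such as buildings. It would be interesting to know whether a finitely generated, fully coherent group can have a non-rigid Cayley graph. Our proof uses compactness, so it also leaves open the problem, raised in \cite{BE,dST}, of finding good bounds on the radius.

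The question of de la Salle and Tessera remains open for many lattices. The proof of Corollary \ref{cor:examples} would extend to uniform lattices in $\PSL(2,\mathbb{C})$, given coherence of their group algebras. The construction in section 4 depends on unipotent elements, and we do not know whether a uniform lattice in $\SL(3,\mathbb{R})$ can have a coherent group algebra. Among finite-index subgroups of $\PSL(n,\Z)$, the undecided ones are those which have torsion but contain no Klein four-group.

Finally, Proposition \ref{prop:ring} does not answer Serre's question of whether every finitely generated subgroup of $\SL(3,\Z)$ is finitely presented; see \cite{YZ} for recent related work. Our module is not obtained from a subgroup, and it would be of interest to know whether this can be avoided.

\begin{thebibliography}{99}
\bibitem{Abe} H. \AA berg, Coherence of amalgamations, {\em J. Algebra} 78 (1982).
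\bibitem{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, {\em 3-Manifold Groups}, European Mathematical Society, 2015.
\bibitem{BFS} U. Bader, A. Furman and R. Sauer, Lattice envelopes, {\em Duke Math. J.} 169 (2020).
\bibitem{BE} I. Benjamini and D. Ellis, On the structure of graphs which are locally indistinguishable from a lattice, {\em Forum Math. Sigma} 4 (2016).
\bibitem{BE2} I. Benjamini and D. Ellis, On the structure of random graphs with constant $r$-balls, arXiv:1802.02002.
\bibitem{BB} M. Bestvina and N. Brady, Morse theory and finiteness properties of groups, {\em Invent. Math.} 129 (1997).
\bibitem{CFI} J.-Y. Cai, M. F\"urer and N. Immerman, An optimal lower bound on the number of variables for graph identification, {\em Combinatorica} 12 (1992).
\bibitem{CCP} T. Ceccherini-Silberstein, M. Coornaert and X. K. Phung, On linear shifts of finite type and their endomorphisms, arXiv:2011.14191.
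\bibitem{Esc} A. Escalier, Local-to-Global-rigidity of lattices in $SL_n(\mathbb{K})$, arXiv:2008.07250.
\bibitem{FLS} S. P. Fisher, M. Linton and P. S\'anchez-Peralta, Coherent RFRS groups, arXiv:2603.16763.
\bibitem{JL} A. Jaikin-Zapirain and M. Linton, On the coherence of one-relator groups and their group algebras, arXiv:2303.05976.
\bibitem{JNW} K. Jankiewicz, S. Norin and D. T. Wise, Virtually fibering right-angled Coxeter groups, {\em J. Inst. Math. Jussieu} 20 (2021).
\bibitem{KL} D. Kielak and M. Linton, Group rings of three-manifold groups, arXiv:2303.15907.
\bibitem{KS} B. Kitchens and K. Schmidt, Automorphisms of compact groups, {\em Ergodic Theory Dynam. Systems} 9 (1989).
\bibitem{LS} P.-H. Leemann and M. de la Salle, Cayley graphs with few automorphisms: the case of infinite groups, {\em Ann. H. Lebesgue} 5 (2022).
\bibitem{Lod} Y. Lodha, A hyperbolic group with a finitely presented subgroup that is not of type $FP_3$, in {\em Geometric and Cohomological Group Theory}, Cambridge University Press, 2018.
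\bibitem{MSSW} A. Margolis, S. Shepherd, E. Stark and D. Woodhouse, Graphically discrete groups and rigidity, arXiv:2303.04843.
\bibitem{dST} M. de la Salle and R. Tessera, Characterizing a vertex-transitive graph by a large ball, {\em J. Topol.} 12 (2019); arXiv:1508.02247.
\bibitem{dST2} M. de la Salle and R. Tessera, Local-to-global rigidity of Bruhat--Tits buildings, arXiv:1512.02775.
\bibitem{Ser} J.-P. Serre, {\em Galois Cohomology}, Springer, 1997.
\bibitem{Tro} V. I. Trofimov, Graphs with polynomial growth, {\em Math. USSR Sbornik} 51 (1985).
\bibitem{YZ} S. Ye and Q. Zhang, $\SL(3,\Z)$ is not Howson, arXiv:2605.25080.
\end{thebibliography}

\end{document}
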